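\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}\nc{\pa}{\partial}\nc{\al}{\alpha}\nc{\la}{\lambda}
\nc{\CC}{\mathbb C}\nc{\ZZ}{\mathbb Z}
\nc{\g}{\mathfrak g}\nc{\ft}{\mathfrak t}\nc{\dd}{\mathfrak d}
\nc{\cA}{\mathcal A}\nc{\cB}{\mathcal B}\nc{\cC}{\mathcal C}
\nc{\cD}{\mathcal D}\nc{\cH}{\mathcal H}\nc{\cK}{\mathcal K}
\nc{\cL}{\mathcal L}\nc{\cM}{\mathcal M}\nc{\cN}{\mathcal N}
\nc{\cO}{\mathcal O}\nc{\cR}{\mathcal R}\nc{\cS}{\mathcal S}
\nc{\hv}{h^\vee}\nc{\tr}{\on{tr}}\nc{\Res}{\on{Res}}
\nc{\dv}{\on{div}}\nc{\gr}{\on{gr}}\nc{\Ad}{\on{Ad}}\nc{\ad}{\on{ad}}

\begin{document}

\title[Quantization of affine Hitchin systems]
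{Quantization of the local hamiltonians of affine Hitchin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct quantum local hamiltonians of the affine Hitchin systems, for
every simple group and every compact Riemann surface. A meromorphic
connection on the canonical bundle determines a sheaf of chiral differential
operators on the moduli space of bundles with level structure. To each
exponent of the affine Lie algebra and each twisted cycle on the surface we
attach the integral of a local field, defined on the whole moduli space. We
prove that these integrals commute.
\end{abstract}

\maketitle

\section*{Introduction}

Affine Lie algebras have organized the theory of soliton equations ever since
Drinfeld and Sokolov \cite{DS} attached to each of them a hierarchy, with
local hamiltonians labeled by the exponents. Enriquez and Frenkel \cite{EF}
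expressed the vertex Poisson structure of these hierarchies in terms of the
Kac-Moody group, and proposed to quantize formulas of this kind in the
language of chiral algebras. Feigin and Frenkel \cite{FF2} later put the
quantization problem in a wider setting, by interpreting soliton systems as
Gaudin models of affine algebras. For a finite-dimensional group, the Gaudin
model is the genus zero case of the Hitchin system, which Beilinson and
Drinfeld \cite{BD} quantized on an arbitrary curve. In this paper we give the
corresponding construction for the local hamiltonians in the affine case.

Classical affine Hitchin systems are two-dimensional field theories whose
spectral parameter lies on a curve $X$. They were introduced in
\cite{Kr,LOZ}, and related models arise from four-dimensional Chern-Simons
theory \cite{CY}. For $X=\mathbb P^1$, Lacroix, Vicedo and Young \cite{LVY1}
conjectured that the quantum local hamiltonians are integrals over twisted
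cycles, with one family for each exponent. Cubic hamiltonians for
$\mathfrak{sl}_M$ were constructed in \cite{LVY2}, and quartic ones for
$\mathfrak{sl}_2$ in \cite{FY}. In \cite{LVY1} it was also shown that affine
opers on an arbitrary curve fibre over the connections on its canonical
bundle. Our concern is the construction of hamiltonians on an arbitrary curve.
We know of no earlier construction of the higher quantum hamiltonians in
positive genus.

Let us state the result. Let $G$ be a simple group, $D$ an effective divisor
on $X$, and $\nabla$ a connection on the canonical bundle $\Omega$ with poles
bounded by $2D$. Let $L$ be the local system of flat $1$-forms on
$X^\circ=X\setminus D$. Let $\cM$ be the moduli space of $G$-bundles
trivialized over $D$ and having no infinitesimal automorphisms. We construct a
canonical sheaf $\cD$ of chiral differential operators on $\cM$, depending on
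$\nabla$ (Thm.~\ref{cdo}). If $T$ is its translation operator, then $\cD/T\cD$
is the sheaf of Lie algebras of integrals of local fields. For each exponent
$n$ of the affine algebra we construct a linear map
$$
\cK_n\otimes H_1(X^\circ,L^{-n})\to H^0(\cM,\cD/T\cD),\qquad
K\otimes\gamma\mapsto Q_K^\gamma .
$$
Here $\cK_n$ is an explicit space of invariant polynomials of degree $n+1$,
whose dimension is the multiplicity of $n$. Our main result
(Thm.~\ref{main}) is that {\em all the $Q_K^\gamma$ commute}, and that the
symbol of $Q_K^\gamma$ is the Hitchin hamiltonian $\int_\gamma K(\Phi)$, where
$\Phi$ is the Higgs field. The maps are injective under mild conditions
(Prop.~\ref{inj}). The proofs are uniform in $G$ and in the genus.

In \cite{BD} the hamiltonians come from the center of a vertex algebra at the
critical level. As a substitute, we introduce in Section 1 a differential
vertex superalgebra $\cC$ attached to the formal disc. It has the form of the
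reduced BRST complexes of \cite{dBT}. Its first quantum correction has the
form of the one-loop differential of holomorphically twisted $N=1$ gauge
theory \cite{B+}. In Section 2 we show that each $K\in\cK_n$ is the leading
term of an element of $\cC$ which is closed up to total derivatives
(Thm.~\ref{local}). We remove the first obstruction by a parity argument, a
device used for the quantum Toda theories in \cite{FF1}. We remove the others
by a filtration argument of the kind used in bihamiltonian cohomology
\cite{LZ,CPS}.

In Section 3 we follow the idea of \cite{EF} of enlarging the algebra of
fields by a group-valued variable, in order to simplify the brackets. Our
variable is a formal trivialization of the bundle. The cohomology of the
enlarged algebra is a chiral version of the Hecke algebroid of \cite{BD}, and
$\cD$ is its quotient. This quotient exists because an anomaly vanishes, by
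the residue theorem; here $\nabla$ takes over the role of the critical level.
The hamiltonians are defined in Section 4. Two longer proofs are postponed to
Section 5.

We mention two questions which are left open. By \cite{LVY1}, the groups
$H^1(X^\circ,L^n)$ also describe the affine opers with underlying connection
$\nabla$. One therefore expects the eigenvalues of the $Q_K^\gamma$ to be
periods of opers for the Langlands dual affine algebra; we prove nothing about
the spectrum here. It would also be interesting to compute the whole space
$H^0(\cM,\cD/T\cD)$, as is done in \cite{BD} for differential operators.

\section{A differential vertex algebra.}

\subsection{Notation.}
Let $G$ be a connected simple complex Lie group of rank $l$, with Lie algebra
$\g$, Cartan subalgebra $\ft$, Weyl group $W$, Coxeter number $h$ and dual
Coxeter number $\hv$. Let $I$ be the set (with multiplicities) of positive
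integers congruent modulo $h$ to the exponents of $\g$. We normalize the
invariant form $(\,|\,)$ so that long roots have square $2$, and use it to
identify $\ft$ with $\ft^*$. For an orthonormal basis $e_a$ of $\g$,
\begin{equation}\label{cas}
\sum_a[e_a,[e_a,x]]=2\hv x,\qquad \sum_a[[e_a,x],[e_a,y]]=-\hv[x,y].
\end{equation}

Set $\dd=\g((\zeta))$, $\dd_+=\g[[\zeta]]$, $\dd_-=\zeta^{-1}\g[\zeta^{-1}]$
and $\langle x,y\rangle=\Res(x|y)d\zeta$. We write $x=x_++x_-$ for
$x\in\dd$. For $x\in\g$, let $x(z)=x/(\zeta-z)\in\dd_-[[z]]$. If $r=[x,y]$,
then $[x(z),y(w)]=r(z;w)$, where $r(z;w)=(r(z)-r(w))/(z-w)$. Iterated divided
differences are denoted by $r(z;z;w)$, etc. For the calculus of
$\la$-brackets we refer to \cite{Kac}.

\subsection{Definition of $\cC$.}
Let $\cC$ be the universal vertex superalgebra generated by even fields
$J\in\dd_-$ (currents) and odd fields $\bar J$, $J\in\dd_-$ (ghosts), with
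$$
[J_\la J']=[J,J'],\qquad [J_\la\bar J']=\overline{[J,J']},\qquad
[\bar J_\la\bar J']=0 .
$$
It has three gradings. The first is the ghost number. The second is the
conformal weight, equal to $1$ on currents and $0$ on ghosts. The third is the
degree, equal to $p+1$ on the current $x\zeta^{-p-1}$ and to $p$ on the
corresponding ghost. The operator $-\pa_\zeta$ induces a derivation $\pa$ of
$\cC$, which acts on generating series as $d/dz$.

Put $\Phi(z)=\sum_a e_a(z)\otimes e_a$ and
$c(z)=\sum_a\bar e_a(z)\otimes e_a$, and set
\begin{equation}\label{d}
d\Phi(z)=-:\![c(z),\Phi(z)]\!:-\hv T\pa c(z),\qquad
dc(z)=-\tfrac12[c(z),c(z)].
\end{equation}
If $x_k$ is the monomial basis of $\dd_+$ and $c(\zeta)=\sum_kc^kx_k$, the
first formula reads
\begin{equation}\label{dJ}
dJ=\sum_k:\!c^k[x_k,J]_-\!:-\hv\sum_k\langle J,\pa_\zeta x_k\rangle\,Tc^k .
\end{equation}

\begin{proposition}
Formulas (\ref{d}) define an odd derivation of $\cC$. It commutes with $\pa$,
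preserves the weight and the degree, and satisfies $d^2=0$.
\end{proposition}

\begin{proof}
Let $\beta(x(z))=\sum_ae_a(z)\otimes[e_a,x](z)$. This is the cobracket of the
Manin triple $(\dd,\dd_-,\dd_+)$, so it is an antisymmetric $1$-cocycle on
$\dd_-$. With $\mu(u\otimes v)=\,:\!\bar uv\!:$ and $\Lambda=-\hv\pa$, we have
$dJ=\mu(\beta J)+T\overline{\Lambda J}$. We must check that $d$ is compatible
with the brackets of the generators. For brackets involving a ghost there are
no double contractions, and the compatibility is the cocycle identity.

For $\beta J=\sum u\otimes v$, set $A(J',J)=\sum[[J',u],v]$. By Wick's formula
and skew-symmetry, $[dJ_\la J']+[J_\la dJ']$ is equal to
$$
\mu(\beta[J,J'])+(\la+T)\,\overline{A(J',J)+[J,\Lambda J']}
+\la\,\overline{A(J,J')+[J',\Lambda J]} .
$$
This is $d[J,J']$ provided that $A(J',J)+[J,\Lambda J']=\Lambda[J,J']$ for all
$J,J'$. Take $J=x(z)$ and $J'=y(w)$. By (\ref{cas}), the left hand side is
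$-\hv(r(z;z;w)+r(z;w;w))=-\hv(\pa_z+\pa_w)r(z;w)$, as required.

Since $d^2$ is a derivation, it is enough to compute it on the generators. We
have $d^2c=0$ by the Jacobi identity, and
$$
d^2\Phi=\tfrac12:\![[c,c],\Phi]\!:-:\![c,[c,\Phi]]\!:+\hv[Tc,\pa c].
$$
By quasi-associativity and (\ref{cas}), the first two terms add up to
$\sum_a[[Tc,e_a],[\pa c,e_a]]=-\hv[Tc,\pa c]$. The other assertions are clear.
\end{proof}

\subsection{Expansion of the differential.}
Until the end of Section 2, $\Phi$ and $c$ stand for $\Phi(0)$ and $c(0)$.
Symmetrization of the creation modes identifies $\cC$ with the free
supercommutative algebra $\cB$ on the components of $\pa^aT^b\Phi$ and
$\pa^aT^bc$. This identification commutes with $\pa$ and $T$. We give
$\pa^aT^b\Phi$ and $\pa^aT^bc$ the {\em bidegree} $(a,b)$, and we say that an
element of bidegree $(k,k)$ has {\em order} $k$.

\begin{lemma}\label{exp}
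We have $d=\sum_{j\ge0}d_j$, where $d_j$ has bidegree $(j,j)$ and is a
differential operator on $\cB$ of order at most $j+1$. The operator $d_0$ is
the derivation with $d_0\Phi=-[c,\Phi]$, $d_0c=-\frac12[c,c]$, and $d_1$ kills
the generators. If $u,v$ are generators labeled by elements of $\ft$, then
$d_1(uv)$ vanishes when $\Phi$, $c$ and their derivatives take values in
$\ft$. For a function $F$ of $\Phi$ alone, with second derivatives $F_{ab}$,
\begin{equation}\label{d1}
d_1F=\tfrac12\sum_{a,b}F_{ab}\Big(([e_a,T\Phi]\,|\,[e_b,\pa c])
-([e_a,Tc]\,|\,[e_b,\pa\Phi])\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $d_j$ be the part of $d$ which lowers the number of currents by $j$. It
has bidegree $(j,j)$, since $d$ preserves weight and degree. A mode of a
generator acts on $\cB$ as a sum over $k\geq0$ of terms involving $k$
brackets. The $k$th term is a differential operator of order at most $k$, and
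each bracket removes one current. The relation $[d,u_{(n)}]=(du)_{(n)}$ now
shows, by induction on $j$, that the commutator of $d_j$ with multiplication
by a generator has order at most $j$.

The normally ordered product $:\!\bar uv\!:$ is the symmetrized product plus
$\frac12T\overline{[u,v]}$. By (\ref{cas}), this correction cancels the last
term of $d\Phi$. So $d=d_0$ on the generators.

Let $u,v$ be generators labeled by $x,y\in\g$. Then $d_1(uv)$ consists of the
terms with one bracket between $du$ and $v$, or between $dv$ and $u$. Each of
them has a factor labeled by an element of $[\g,x]$ or $[\g,y]$. For
$x,y\in\ft$, these spaces are orthogonal to $\ft$.

Finally, let $u=x(0)$ and $v=y(0)$. Brackets between creation modes cancel
under symmetrization. The remaining terms come from the part
$\bar u'_{(-2)}v'_{(0)}+v'_{(-2)}\bar u'_{(0)}$ of the $(-1)$st mode of each
product $\bar u'v'$ in $du$ and $dv$. They give
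$$
d_1(uv)=\tfrac12\sum_a\Big(T\bar e_a\cdot\pa[[e_a,x],y]
+T[e_a,x]\cdot\pa\overline{[e_a,y]}\Big)+(x\leftrightarrow y),
$$
which is equivalent to (\ref{d1}).
\end{proof}

\section{Closed densities.}

\subsection{The polynomials $K$.}
We identify $G$-invariant polynomials on $\g$ with $W$-invariant polynomials
on $\ft$, and denote gradients by a prime. For $n>0$, let $\cK_n$ be the space
of invariant polynomials $K$ of degree $n+1$ such that
\begin{equation}\label{K}
\pa_\xi K'=\frac n{\hv}\sum_{\al>0}\frac{\al(\xi)\,\al(K')}{\al(x)}\,\al,
\qquad x,\xi\in\ft .
\end{equation}
The components of $K'$ are singular polynomials in the sense of \cite{DJO}.
For simply laced $\g$, the next statement is contained in \cite{FS}.

\begin{proposition}
The dimension of $\cK_n$ is the multiplicity of $n$ in $I$.
\end{proposition}

\begin{proof}
Consider (\ref{K}) as a system for a $\ft$-valued function $Y$ in place of
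$K'$, with a real number $\nu$ in place of $n/\hv$. This is the
Knizhnik-Zamolodchikov system in the reflection representation. It is
integrable and $W$-equivariant \cite{DJO}. So the braid group, with generators
$\sigma_1,\ldots,\sigma_l$, acts on its $l$-dimensional space $\cS_\nu$ of
solutions. The solutions are homogeneous of degree $\nu\hv$. Since the
coefficient matrices are symmetric, the solutions are gradients, and
$\cS_{-\nu}$ is dual to $\cS_\nu$.

Let $\nu>0$. The residue along the wall $\al=0$ has the eigenvalue
$\nu(\al|\al)$ once and the eigenvalue $0$ with multiplicity $l-1$. So an
invariant solution is bounded near the generic points of the walls, and is a
polynomial. Thus $\cK_n$ is the space of invariants of $\cS_{n/\hv}$.

In $\cS_{-\nu}$, the solutions which are holomorphic along the $i$th simple
wall form a hyperplane $H_i$, fixed pointwise by $\sigma_i$. An element of
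$\bigcap H_i$ is an entire function of negative degree, hence zero. Therefore
the lines $H_i^\perp\subset\cS_\nu$ are independent. They contain the images
of the operators $\sigma_i-1$. The identity
$\sigma_1\cdots\sigma_l-1=\sum_i(\sigma_i-1)\sigma_{i+1}\cdots\sigma_l$ now
shows that the invariants of $\cS_\nu$ are the fixed vectors of
$\sigma=\sigma_1\cdots\sigma_l$.

The braid $\sigma^h$ is the full rotation of $\ft$ \cite{BS}, so it acts by
$e^{2\pi i\nu\hv}$. Hence $e^{-2\pi i\nu\hv/h}\sigma$ has order dividing $h$,
and its eigenvalues do not depend on $\nu$. For $\nu=0$ it is a Coxeter
element. Its eigenvalues are thus the numbers $e^{\pm2\pi im/h}$, where $m$
runs over the exponents of $\g$ and the sign is immaterial. Take $\nu=n/\hv$.
\end{proof}

\subsection{Reduction to the invariants.}
We write $F\equiv F'$ if $F-F'$ is a sum of a $\pa$-derivative and a
$T$-derivative. We use the following facts of variational calculus, for $\cB$
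and for the similar algebras below.

(V1) In positive ghost number these algebras are projective
$\CC[\pa,T]$-modules, because the derivatives of the ghosts span a free
module. So the Koszul complex of $\pa$ and $T$ is exact there. An element of
ghost number one is congruent to a unique element in which the ghosts are not
differentiated.

(V2) In ghost number zero, with coefficients holomorphic on a ball, an element
of positive order is $\equiv0$ if and only if its variational derivative
vanishes. An expression which satisfies the Helmholtz conditions is a
variational derivative (see \cite{Ol}, Sect.~5.4).

Let $P_1,\ldots,P_l$ be basic invariant polynomials. At a regular element of
$\g$, their gradients form a basis of the centralizer, which is abelian. The
map $P:\g\to\CC^l$ is flat, and the nonregular elements have codimension $3$
\cite{Ko}. Fix a regular element $x_0$. Let $\cB_{x_0}$ be obtained from $\cB$
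by allowing as coefficients the germs at $x_0$ of holomorphic functions of
$\Phi$. The differential operators $d_j$ act on it.

Let $\cR$ be the algebra of differential polynomials, with respect to $\pa$
and $T$, in even variables $P_i$ and odd variables $\gamma_i$,
$i=1,\ldots,l$, with coefficients holomorphic near $P(x_0)$. The $1$-forms
$$
C_{ij}=\sum_{\al>0}\al(P_i')\,\al(P_j')\,\frac{d\al}{\al}
$$
on $\ft$ are polynomial and $W$-invariant. So they are polynomial $1$-forms in
the variables $P_i$. We denote by $C(\xi)$ the value of the matrix $(C_{ij})$
on a tangent vector $\xi$. We call $x_0$ {\em good} if $\det C(\xi)\ne0$ for
some tangent vector at $P(x_0)$.

\begin{lemma}\label{red}
{\rm(a)} The cohomology of $d_0$ on $\cB_{x_0}$ is $\cR$. The class of a
cocycle is its restriction to $c=\sum\gamma_iP_i'(\Phi)$. The same holds
modulo total derivatives.

{\rm(b)} The differential $\delta$ induced by $d_1$ on $\cR$ is a derivation
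commuting with $\pa$ and $T$. We have
\begin{equation}\label{deltaP}
\delta P=C(\pa P)\,T\gamma-C(TP)\,\pa\gamma+B\gamma,
\end{equation}
where the matrix $B$ is bilinear in $\pa P$ and $TP$. If $K\in\cK_n$, then
$\delta K\equiv0$.

{\rm(c)} The complement of the set of good elements has codimension at least
$2$ in $\g$.
\end{lemma}

\begin{proof}
(a) Choose a local section $\sigma$ of $P$ through $x_0$, and write
$\Phi=\Ad(g)\sigma(P)$ with $g$ a holomorphic function of $\Phi$. The element
$\tilde c=\Ad(g^{-1})c+g^{-1}d_0g$ centralizes $\sigma(P)$. Hence
$d_0\tilde c=-\frac12[\tilde c,\tilde c]=0$. Define closed elements
$\gamma_i$ by $\tilde c=\sum\gamma_iP_i'(\sigma(P))$.

Complete the $P_i$ to a system of coordinates by functions $y_a$ vanishing on
the section. Then the $\gamma_i$ and the $d_0y_a$ form a basis of the ghosts.
So $\cB_{x_0}$ is the de Rham complex of the variables $\pa^iT^jy_a$, with
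coefficients in $\cR$. The Poincar\'e homotopy commutes with $\pa$ and $T$,
and (a) follows.

(b) It is enough to check the assertions near regular semisimple points, which
are dense. By $G$-equivariance we may take $x_0\in\ft$. Take $\ft$ as the
section, and $g\in\exp\ft^\perp$. Then the elements of
$\cR\subset\cB_{x_0}$ are invariant under the torus, so their first
derivatives in the root directions vanish along $\ft$. By Lemma \ref{exp}, the
second order part of $d_1$ therefore contributes nothing to $\delta$ of a
product. So $\delta$ is a derivation.

At $x\in\ft$, the Hessian of an invariant function $F$ acts on the root space
$\g_\al$ by $\al(F')/\al(x)$. Hence (\ref{d1}) gives
\begin{equation}\label{deltaF}
\delta F=\sum_{\al>0}\frac{\al(F')}{\al(x)}
\big(\al(\pa x)\al(Tc)-\al(Tx)\al(\pa c)\big).
\end{equation}
Substituting $c=\sum\gamma_jP_j'$, we obtain (\ref{deltaP}). For $K\in\cK_n$,
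(\ref{K}) gives $\delta K=\frac{\hv}n(\pa(K'|Tc)-T(K'|\pa c))$.

(c) On the Euler field, $C_{ij}=\hv(P_i'|P_j')$. This matrix is invertible off
the discriminant. At a generic point of the wall $\al=0$, replace the $P_i$ by
the local coordinates given by $\al^2/2$ and by linear functions orthogonal to
$\al$. On the Euler field, $C$ then has zero first row and column and an
invertible complementary minor. On $\pa/\pa(\al^2/2)$, its first diagonal
entry is $(\al|\al)^2$. So $C$ is invertible on some combination of these two
vectors.
\end{proof}

\begin{lemma}\label{van}
Let $x_0$ be good.

{\rm(a)} If $F\in\cR$ has ghost number $0$ and order $k\ge1$, and
$\delta F\equiv0$, then $F\equiv0$.

{\rm(b)} If $\Theta\in\cR$ has ghost number $1$ and order $k\ge3$, and
$\delta\Theta\equiv0$, then $\Theta\equiv\delta F$ for some $F\in\cR$ of order
$k-1$.
\end{lemma}

We prove this lemma in Sect.~5.1.

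\subsection{Construction of the densities.}

\begin{theorem}\label{local}
Let $K\in\cK_n$. There is an element $S\in\cC$ of ghost number $0$, and of
weight and degree $n+1$, whose term of order zero is $K(\Phi)$ and such that
$dS\equiv0$. It is unique up to total derivatives.
\end{theorem}

\begin{proof}
We first construct a formal solution $S=K+S_1+S_2+\cdots$ in $\cB_{x_0}$, for
a good element $x_0$, with $S_k$ of order $k$. Suppose that
$S=K+\cdots+S_k$ satisfies $dS\equiv0$ in orders $\le k$. Let $\Theta$ be the
term of order $k+1$ in $dS$. Since $d^2=0$, we have $d_0\Theta\equiv0$, and
the class $\bar\Theta\in\cR$ satisfies $\delta\bar\Theta\equiv0$. If
$\bar\Theta\equiv0$, we can choose $S_{k+1}$ with
$d_0S_{k+1}\equiv-\Theta$ and continue.

For $k=0$, we have $\bar\Theta=\delta K\equiv0$.

For $k=1$, let $\theta$ be a Chevalley involution, equal to $-1$ on $\ft$. The
regular elements $x_0$ and $-\theta x_0$ have the same invariants, so they are
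conjugate. Composing $\theta$ with an inner automorphism, we obtain
$\vartheta$ with $\vartheta x_0=-x_0$. Let $\tau$ be the automorphism of $\cC$
given by $\vartheta$, multiplied by $(-1)^{\text{weight}}$. It commutes with
$d$, acts on $\cB_{x_0}$, and fixes $K$. On $\cR$ it fixes the $P_i$, changes
the sign of the $\gamma_i$, and anticommutes with $T$. So
$\tau\bar\Theta\equiv-\bar\Theta$. Replacing $S$ by $\frac12(S+\tau S)$, we get
$\bar\Theta\equiv0$.

For $k\ge2$, Lemma \ref{van}(b) gives $\bar\Theta\equiv\delta F$. We replace
$S_k$ by $S_k-F$. Since $d_0F=0$, the lower orders are not affected.

The solution is unique up to total derivatives. Indeed, the lowest term of the
difference of two solutions is $d_0$-closed and $\delta$-closed modulo total
derivatives, so Lemma \ref{van}(a) applies to it. For $S_k$, this argument
uses only the equations of order $\le k+1$. Hence the variational derivatives
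$E_k$ of the local solutions $S_k$ glue to holomorphic expressions on the set
of good elements. By Lemma \ref{red}(c) and Hartogs' theorem, they extend to
$\g$.

The weight operator commutes with $d$. By uniqueness, $S$ is therefore
homogeneous of weight $n+1$ modulo total derivatives. So $E_k$ is homogeneous
of degree $n-k$ in $\Phi$ and its derivatives. It is thus a polynomial, and it
vanishes for $k>n$. By (V2) and Euler's identity, the element
$$
K+\sum_{k=1}^n\frac{(\Phi|E_k)}{n+1-k}\in\cC
$$
is congruent to the local solutions. By (V1), its differential is a total
derivative in $\cC$. Its uniqueness follows from the local uniqueness and
(V2).
\end{proof}

\begin{remark}
For $K=\frac12(x|x)$ we have $S=K(\Phi)$, and (\ref{d1}) gives
$dS=\hv(\pa(\Phi|Tc)-T(\Phi|\pa c))$. This is the analogue of the one-loop
exactness of the divergence of the stress tensor in \cite{B+}. Distinguished
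invariant polynomials labeled by $I$ were found, in the classical principal
chiral models, in \cite{EHMM}.
\end{remark}

\section{Chiral differential operators on the moduli space.}

\subsection{The Hecke action.}
Let $X$ be a compact connected Riemann surface, and let $D$, $\nabla$,
$X^\circ$, $L$ be as in the Introduction. A local coordinate $z$ on $X^\circ$
is {\em flat} if $\nabla dz=0$. Flat coordinates are unique up to affine
transformations.

Let $\cM$ be the moduli space of $G$-bundles $E$, trivialized over $D$, with
$H^0(X,\g_E(-D))=0$. It is a smooth orbifold. Its cotangent space at $E$ is
the space $H^0(X,\g_E\otimes\Omega(D))$ of Higgs fields. We work on a chart
$U$, which is a ball carrying a universal family. All our constructions are
functorial in this family, so they glue over $\cM$.

Let $X'\subset X^\circ$ be a connected noncompact open subset. By Grauert's
theorem, the family is trivial over $X'\times U$. Let $Z$ be the space of
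$m$-tuples of distinct points $z_i\in X'$, $m\geq1$. Let $Y$ be the space of
points of $Z\times U$ together with formal trivializations of $E$ at the
$z_i$. It is a torsor over $Z\times U$ for the group $B=G[[\zeta]]^m$, where
$\zeta$ is a flat coordinate centered at the point in question. A
trivialization over $X'\times U$ gives $Y=Z\times U\times B$, and we put
$\cO(Y)=\cO(Z\times U)\otimes\CC[B]$.

From now on, $\dd$ and $\dd_\pm$ denote the sums of $m$ copies of the algebras
of Sect.~1.1. We recall the Hecke action (\cite{BD}; \cite{FB}, Ch.~17, 18).
The action of $\dd_+$ on $Y$ extends to a homomorphism $x\mapsto\xi_x$ from
$\dd$ to the vector fields on $Y$ relative to $Z$. This action is transitive,
and the stabilizer of $y\in Y$ is
$$
\Gamma_y=H^0(X\setminus\{z_i\},\g_E(-D))\subset\dd .
$$
We have $\Gamma_y\cap\dd_+=0$ and $\dd/(\Gamma_y+\dd_+)=T_E\cM$. Moving the
point $z_i$ and re-expanding the trivialization defines a derivation $\pa_i$
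of $\cO(Y)$. For $x$ in the $i$th copy we have
$[\pa_i,\xi_x]=-\xi_{\pa_\zeta x}$, and $\pa_i$ commutes with the other
copies.

The $B$-equivariant functions $Y\to\dd/\dd_+$ form the Hecke algebroid $\cL$
on $Z\times U$. It maps onto the tangent sheaf of $U$. The kernel $\cN$
consists of the polar parts $s_-$ of the $B$-equivariant functions $s$ with
$s(y)\in\Gamma_y$.

\subsection{Extension of $\cC$ by the functions on $Y$.}
Let $\cO(JY)$ be the algebra of functions on the jet space of $Y$ relative to
$Z$. It is a commutative vertex algebra. Let $\cA$ be its semidirect product
with $\cC^{\otimes m}$, defined by
$$
[J_\la f]=\xi_Jf,\qquad[\bar J_\la f]=0,\qquad f\in\cO(Y)
$$
(cf.\ \cite{AG,GMS}). As a vector space, $\cA=\cC^{\otimes m}\otimes\cO(JY)$,
with the creation modes of $\cC^{\otimes m}$ acting on $\cO(JY)$. We extend
$d$ to $\cA$ by $df=\sum_kc^k\xi_{x_k}f$. This is legitimate, because by
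(\ref{dJ})
$$
[dJ_\la f]+[J_\la df]
=\sum_kc^k\big(\xi_{[x_k,J]_-}+\xi_{[x_k,J]_+}+\xi_J\xi_{x_k}\big)f=d(\xi_Jf).
$$
Clearly $d^2f=0$. The $\pa_i$ extend to derivations of $\cA$ commuting with
$d$, which act as $\pa$ on the $i$th copy of $\cC$.

Formula (\ref{dJ}) is invariant under rescaling of $\zeta$. So $\cA$ is
defined over the whole of $Z$, and an element of degree $p$ of the $i$th copy
of $\cC$ gives a section of $\cA$ twisted by $\Omega^p$ in the variable $z_i$.
We leave these twists implicit.

We filter $\cA$ by the number of currents. Let $\cH=H^0(\cA,d)$; it is a
vertex subalgebra of the part $\cA^0$ of ghost number zero.

\begin{lemma}\label{coh}
We have $H^1(\cA,d)=H^2(\cA,d)=0$, and $\gr\cH$ is the algebra of functions on
the jet space of the total space of $\cL^*$. A trivialization of the family
over $X'\times U$ defines a projection $\pi:\cA^0\to\cH$ which preserves the
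filtration and commutes with $T$ and the $\pa_i$.
\end{lemma}

\begin{proof}
The complex $\gr\cA$ is the Chevalley complex of the Lie algebra of the jet
group $JB$, with coefficients in the functions on the jet space of
$Y\times(\dd/\dd_+)^*$. Since $Y$ is a trivial $B$-torsor, this complex is the
tensor product of the invariants with the de Rham complex of $JB$. The latter
has the cohomology of $G^m$, which vanishes in degrees $1$ and $2$. The
filtration is finite in each weight, so the first two assertions follow.

Let $\varrho$ be the map on $\cA^0$ which restricts the factor $\cO(JY)$ to
the section $Z\times U\times\{1\}$. It commutes with $T$ and the $\pa_i$. Its
restriction to $\cH$ is bijective, since this is true on $\gr\cH$. Put
$\pi=(\varrho|_\cH)^{-1}\varrho$.
\end{proof}

\subsection{The sheaf $\cD$.}
We use the following results of \cite{GMS}. The components of weight $0$ and
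$1$ of a graded vertex algebra form a vertex algebroid, and passing to this
truncation has a left adjoint, the envelope. Suppose that the weight $0$
component is $\cO_U$, and that the weight $1$ component is an extension of the
tangent sheaf by $\Omega^1_U$. Then the envelope is called a sheaf of chiral
differential operators. Its associated graded is the sheaf of functions on the
jet space of $T^*U$, and on a ball it is isomorphic to the
$\beta\gamma$-system.

By Lemma \ref{coh}, $\cH_0=\cO(Z\times U)$, and $\cH_1$ is an extension of
$\cL$ by the $1$-forms along $U$. Moreover, $\cH$ is the envelope of this
vertex algebroid. Indeed, the associated graded of the envelope is a quotient
of the algebra of functions on the jet space of $\cL^*$, and it maps to
$\gr\cH$ by the identity on generators.

The pairing $a_{(1)}b$ on $\cH_1$ is symmetric. It pairs a $1$-form with $a$
through the vector field defined by $a$, and it satisfies
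\begin{equation}\label{lin}
(f_{(-1)}a)_{(1)}b=f\,a_{(1)}b-a(b(f)).
\end{equation}
So it induces an $\cO$-bilinear form on $\cN$.

\begin{lemma}\label{iso}
This form on $\cN$ is zero.
\end{lemma}

We prove this lemma in Sect.~5.2.

\begin{theorem}\label{cdo}
The connection $\nabla$ determines a sheaf $\cD$ of chiral differential
operators on $\cM$, together with homomorphisms from the algebras $\cH$ to the
holomorphic functions on $Z$ with values in $\cD(U)$. These homomorphisms take
$\pa_i$ to $\pa/\pa z_i$ and are compatible with adding points. On symbols,
they are given by restriction to Higgs fields.
\end{theorem}

\begin{proof}
Let $\mathfrak r\subset\cH_1$ be the radical of the pairing, and let
$\tilde s\in\cH_1$ lift a section of $\cN$. By (\ref{lin}) and Lemma
\ref{iso}, the map $a\mapsto a_{(1)}\tilde s$ is $\cO$-linear and factors
through the tangent sheaf. So it is a $1$-form. Subtracting this form from
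$\tilde s$, we obtain the unique lift lying in $\mathfrak r$. Thus
$\mathfrak r\simeq\cN$.

The radical is stable under $f_{(-1)}$, by (\ref{lin}). It is stable under the
operators $a_{(0)}$ and $\pa_i$, which are derivations of the pairing. By
skew-symmetry it is an ideal of the vertex algebroid. The quotient
$\cH_1/\mathfrak r$ is an extension of the tangent sheaf by $1$-forms. Its
envelope is a family $\cD_{z_1,\ldots,z_m}$ of sheaves of chiral differential
operators, and $\cH$ maps onto it. By Serre duality, the map on symbols is
restriction to Higgs fields.

Adding a point gives a homomorphism between the differential algebras $\cA$,
hence between the algebras $\cH$. It preserves the pairing and the vector
fields. By Lemma \ref{iso}, it takes the radical into the radical. So it
induces a morphism of sheaves of chiral differential operators, which is
necessarily an isomorphism. These isomorphisms are transitive, and they
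identify all the $\cD_{z_1,\ldots,z_m}$ with one sheaf $\cD$.

Locally on $Z$, we may compute this identification by adding a fixed point
$z_0$. This shows that it is holomorphic. It takes $\pa_i$ to $\pa/\pa z_i$,
because $\pa_i$ kills the algebra $\cA$ of the point $z_0$.
\end{proof}

\section{The hamiltonians.}

\subsection{Definition and commutativity.}
The zeroth product makes $\cD/T\cD$ a sheaf of Lie algebras, which acts on
every $\cD$-module. A section of weight $n+1$ has a symbol, which is a
function of degree $n+1$ on $T^*\cM$. For a Higgs field $\Phi$, the expression
$K(\Phi)$ is a section of $\Omega^{n+1}$ on $X^\circ$, that is, a $1$-form with
coefficients in $L^n$.

\begin{theorem}\label{main}
For each $n\in I$ there is a canonical linear map
$$
\cK_n\otimes H_1(X^\circ,L^{-n})\to H^0(\cM,\cD/T\cD),\qquad
K\otimes\gamma\mapsto Q_K^\gamma,
$$
such that $Q_K^\gamma$ has weight $n+1$ and symbol $\int_\gamma K(\Phi)$. For
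all $n_1,n_2\in I$, all $K_i\in\cK_{n_i}$ and all cycles $\gamma_i$,
$$
[Q_{K_1}^{\gamma_1},Q_{K_2}^{\gamma_2}]=0 .
$$
\end{theorem}

\begin{proof}
Take $m=1$, and let $S$ be the density of Thm.~\ref{local}. Write
$dS=\pa A+TB$. By (V1), there is $C\in\cC$ with $dA=TC$, $dB=-\pa C$ and
$dC=0$. By Lemma \ref{coh}, we can successively solve the equations
$$
dC'=C,\qquad dA'=A-TC',\qquad dB'=B+\pa C'
$$
in $\cA$, over $X'\times U$. Then
\begin{equation}\label{hat}
\hat S=S-\pa A'-TB'
\end{equation}
is closed, so it lies in $\cH$. Its image is a $1$-form $Q(z)$ on $X'$ with
coefficients in $L^n\otimes\cD(U)$. We put $Q_K^\gamma=\int_\gamma Q(z)$.

Applying $\pi$ to (\ref{hat}), we see that $\hat S$ and $\pi(S)$ differ by an
element of $\pa\cH+T\cH$. The first does not depend on the trivialization, and
the second does not depend on $A'$ and $B'$. So the class of $Q_K^\gamma$
modulo $T\cD$ depends on none of these choices, nor on the choice of $S$. It
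is compatible with shrinking $U$ and $X'$, and so it defines a section over
$\cM$. The symbol of $\pi(S)$ is $K(\Phi)$, which gives the symbol of
$Q_K^\gamma$.

If $D\neq0$ we take $X'=X^\circ$. If $D=0$ we remove one point from $X$. The
integral over a small loop around this point vanishes, as we see by computing
it in a disc containing the point. So in all cases $Q_K^\gamma$ depends only
on the class of $\gamma$ in $H_1(X^\circ,L^{-n})$.

To prove commutativity, take $m=2$. Place $S_1$ at the point $z$ and $S_2$ at
the point $w$. They lie in different factors of $\cC^{\otimes2}$, so
$(S_1)_{(0)}S_2=0$. By (\ref{hat}),
$$
(\hat S_1)_{(0)}\hat S_2=-\pa_z\big((A_1')_{(0)}\hat S_2\big)
-\pa_w\big((S_1)_{(0)}A_2'\big)-T\big((S_1)_{(0)}B_2'\big).
$$
Apply $\pi$, and map the result to $\cD$. We obtain
$$
Q_1(z)_{(0)}Q_2(w)=\pa_zF_1+\pa_wF_2\quad\bmod T\cD(U),
$$
where $F_1$ and $F_2$ are holomorphic for $z\ne w$. The left hand side is
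holomorphic on the whole of $X'\times X'$.

Let $\rho(w)$ be the integral of $F_2\,dz$ over a small circle around $w$. The
last equation shows that $\pa_w\rho=0$ modulo $T\cD(U)$. So $\rho$ is a flat
section of $L^{n_1+n_2}\otimes\cD(U)/T\cD(U)$. Choose $\gamma_1$ and
$\gamma_2$ transversal. By Stokes' formula on $\gamma_1\times\gamma_2$, the
commutator is a linear combination of the values of $\rho$ at their
intersection points. It remains to show that $\rho=0$.

This is clear if $L^{n_1+n_2}$ has nontrivial monodromy. If $X^\circ$ is
simply connected, there is nothing to prove. Otherwise there is a form
$\omega\in H^0(X,\Omega(D))$ with a nonzero period on $X^\circ$. Replace
$\nabla$ by $\nabla+\epsilon\omega$, and treat $\epsilon$ as one more
coordinate on $Z$. All the constructions above are then holomorphic in
$\epsilon$. The monodromy is nontrivial for small $\epsilon\ne0$, so the
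operator $\rho_{(0)}$ vanishes for these values, and hence for $\epsilon=0$.
In the $\beta\gamma$-system, the values of $\rho_{(0)}$ on the generators are,
up to sign, the variational derivatives of $\rho$. As $\rho$ has positive
weight and $U$ is a ball, we conclude that $\rho\in T\cD(U)$.
\end{proof}

\subsection{Linear independence.}
Suppose that $D=p_1+\cdots+p_N$ is reduced and that $\nabla$ has simple poles.
Near $p_j$, in a local coordinate $s$, the flat forms behave like
$s^{k_j/\hv}ds$. We call the numbers $k_j$ the levels. If $X$ has genus $g$,
the only constraint on them is $\sum k_j=\hv(2g-2)$.

\begin{proposition}\label{inj}
Assume that $N\ge3$ and that no $n(1+k_j/\hv)$ is a negative integer. Then the
map of Thm.~\ref{main} is injective. Each exponent $n$, counted with
multiplicity, thus gives at least $2g-2+N$ linearly independent hamiltonians.
\end{proposition}

\begin{proof}
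The residues of $\nabla$ on $\Omega(D)^n$ are the numbers $-n(1+k_j/\hv)$, and
they are not positive integers. By \cite{De}, the complex
$\Omega(D)^n\to\Omega(D)^{n+1}$ then computes the cohomology of $L^n$ on
$X^\circ$. Since $H^1(X,\Omega(D)^n)=0$, the space $H^0(X,\Omega(D)^{n+1})$
maps onto $H^1(X^\circ,L^n)$. Since $\deg\Omega(D)\ge2g+1$, this space is
spanned by the powers $\omega^{n+1}$ with $\omega\in H^0(X,\Omega(D))$
\cite{Mu}.

The trivial bundle belongs to $\cM$. On its Higgs field $x\otimes\omega$, with
$x\in\g$, the symbol of $Q_K^\gamma$ takes the value
$K(x)\int_\gamma\omega^{n+1}$. These values separate the elements of
$\cK_n\otimes H_1(X^\circ,L^{-n})$. The last assertion follows by computing
the Euler characteristic of $X^\circ$.
\end{proof}

\begin{remark}
For $X=\mathbb P^1$, the flat forms are the multiples of
$\prod(s-p_j)^{k_j/\hv}ds$. Our integrals then have the hypergeometric shape
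predicted in \cite{LVY1}.
\end{remark}

\section{The proof of Lemma \ref{van} and Lemma \ref{iso}}

\subsection{Proof of Lemma \ref{van}}
Let $F$ have ghost number zero, and let $E=(E_i)$ be its variational
derivative with respect to the $P_i$. Then
$\delta F\equiv\sum E_i\,\delta P_i\equiv\sum_j(\mathsf DE)_j\gamma_j$, where
by (\ref{deltaP})
$$
\mathsf DE=-T\big(C(\pa P)E\big)+\pa\big(C(TP)E\big)+B^tE .
$$

We claim that $\mathsf D$ kills no nonzero vector $E$ of positive order, even
with entries in the field of fractions of $\cR^0$. Let $b\ge1$ be the largest
integer such that $E$ depends on one of the variables $\pa^aT^bP_i$. The
derivative of $\mathsf DE$ with respect to $\pa^aT^{b+1}P_i$ is $-C(\pa P)$
times the derivative of $E$ with respect to $\pa^aT^bP_i$. It is nonzero,
because $\Delta=\det C(\pa P)\neq0$. This proves the claim, and (a) follows by
(V1) and (V2).

To prove (b), consider the complex $\cR[\Delta^{-1}]$. We call the second
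component of the bidegree the $T$-degree. Let us show that the cohomology of
$\delta$ in ghost number $p$ vanishes in $T$-degrees greater than $p$.

Grade the complex by the number of factors $\pa^aT^bP_i$ with $b\ge1$. This
number is bounded in each $T$-degree. By (\ref{deltaP}), $\delta$ is the sum
of terms which do not decrease it and of a derivation $\delta_{-1}$ which
lowers it by one. We have
$$
\delta_{-1}(\pa^aT^bP)=\pa^a\big(C(\pa P)\,T^{b+1}\gamma\big),\qquad b\ge1,
$$
and $\delta_{-1}$ kills the other generators. Since $\Delta$ is invertible,
the right hand sides, together with the $\pa^a\gamma$ and the $\pa^aT\gamma$,
form a basis of the odd generators. So $\delta_{-1}$ is a de Rham
differential. Its cohomology is the exterior algebra on the $\pa^a\gamma_i$
and $\pa^aT\gamma_i$, with coefficients of $T$-degree zero. In ghost number
$p$, this algebra has no elements of $T$-degree greater than $p$. The spectral
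sequence of the filtration gives the same vanishing for $\delta$.

Now write $\delta\Theta=\pa A_1+TA_2$. By (V1), there is an element $A_3$ with
$\delta A_1=TA_3$, $\delta A_2=-\pa A_3$ and $\delta A_3=0$. The pairs (ghost
number, $T$-degree) of $A_3$, $A_1$, $A_2$ and $\Theta$ are $(3,k+1)$,
$(2,k+1)$, $(2,k)$ and $(1,k)$. Since $k\ge3$, they all lie in the range of
vanishing. So we can successively solve
$$
\delta A_3'=A_3,\quad\delta A_1'=A_1-TA_3',\quad\delta A_2'=A_2+\pa A_3',
\quad\delta F=\Theta-\pa A_1'-TA_2'
$$
in $\cR[\Delta^{-1}]$, with $F$ of order $k-1$.

Formula (\ref{deltaP}) keeps its form when $\pa$ and $T$ are exchanged. So the
same argument gives a solution $\tilde F$ of $\delta\tilde F\equiv\Theta$ in
$\cR[\tilde\Delta^{-1}]$, where $\tilde\Delta=\det C(TP)$. The variational
derivatives of $F$ and $\tilde F$ have the same image under $\mathsf D$. By
the claim, they are equal; denote them by $E$.

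The ring $\cR^0$ is factorial. A common irreducible factor of $\Delta$ and
$\tilde\Delta$ would depend only on $P$ and vanish at $P(x_0)$, which is
impossible since $x_0$ is good. Hence $E$ has entries in $\cR^0$. It satisfies
the Helmholtz conditions, so by (V2) it is the variational derivative of an
element $F_0\in\cR^0$. By (V1), $\delta F_0\equiv\Theta$ in $\cR$.\qed

\subsection{Proof of Lemma \ref{iso}}
Let $s$ be a $B$-equivariant function with $s(y)\in\Gamma_y$. Write
$s_-=\sum f_iJ_i$, a finite sum over a basis of $\dd_-$. A lift of $s_-$ to
$\cH_1$ has the form $\tilde s=\sum(f_i)_{(-1)}J_i+\omega$, where $\omega$ is
a $1$-form on $Y$. By polarization, it is enough to show that
$\tilde s_{(1)}\tilde s$ vanishes at each point $y$. We first express this
number as a trace, and then compute the trace.

For a $\dd_-$-valued function $F=\sum F_iJ_i$, put $\dv F=\sum\xi_{J_i}F_i$.
For a $\dd$-valued function $F$, let $\xi_F$ be the vector field equal to
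$\xi_{F(y)}$ at each point $y$. In particular $\xi_s=0$, so that
$\xi_{s_-}=-\xi_{s_+}$.

The coefficients of the $Tc^k$ in the equation $d\tilde s=0$ give
\begin{equation}\label{om}
\omega(\xi_x)=\dv(\xi_xs_-)+\hv\langle s_-,\pa_\zeta x\rangle,\qquad
x\in\dd_+ .
\end{equation}
Here the first term comes from quasi-associativity applied to
$(df_i)_{(-1)}J_i$, and the second from the last term of (\ref{dJ}). Let
$s^0=s(y)$, viewed as a constant function. Using (\ref{lin}) and the identity
$J_{(1)}(f_{(-1)}J')=-\xi_{J'}\xi_Jf$, and then (\ref{om}), we find at $y$
\begin{align}
\tilde s_{(1)}\tilde s
&=-\dv(\xi_{s^0_-}s_-)-\dv(\xi_{s_-}s_-)+2\omega(\xi_{s_-})\notag\\
&=\dv(\xi_{s-s^0}s_-)+\dv(\xi_{s_+-s^0_+}s_-)
-2\hv\langle s_-,\pa_\zeta s_+\rangle.\label{pair}
\end{align}

Let $p$ and $q$ be the projections of $\dd$ onto $\dd_+$ and $\dd_-$. Let
$\mathsf s(x)=(\xi_xs)(y)$ for $x\in\dd$. The first two terms of (\ref{pair})
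are $\tr(q\mathsf s\mathsf sq)$ and $\tr(q\mathsf sp\mathsf sq)$.

Put $a=\ad s^0$. The operator $\mathsf s$ vanishes on $\Gamma_y$ and equals
$a$ on $\dd_+$. Since $[\xi_x,\xi_s]=0$, the image of $\mathsf s-a$ lies in
$\Gamma_y$. Choose a finite-dimensional complement $\mathfrak m$ to
$\Gamma_y\oplus\dd_+$, and let $\Pi$ be the projection onto
$\mathfrak m\oplus\dd_+$ along $\Gamma_y$. The number we are computing depends
only on $s^0$. Adding to $s$ sections multiplied by functions on $U$ which
vanish at our point, we may therefore assume that $\mathsf s=a\Pi$.

We use Tate's trace \cite{Ta}. A lattice is a subspace of $\dd$ commensurable
with $\dd_+$. The continuous operators which kill a lattice and have image in
a lattice form an ideal, on which the trace is defined, is cyclic, and is
invariant under transposition. The operator $e=\Pi-p$ lies in this ideal, and
$\Pi q=e=eq$. Since $a$ preserves $\Gamma_y$, we have $\Pi a\Pi=\Pi a$. Hence
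$$
\tr(q\mathsf s\mathsf sq)+\tr(q\mathsf sp\mathsf sq)
=\tr(qapaq)+\tr(eaqa)+\tr(eapa)=\tr(qapaq)+\tr(ea^2).
$$
In the monomial basis, (\ref{cas}) gives
$\tr(qapaq)=2\hv\langle s_-,\pa_\zeta s_+\rangle$. This cancels the last term
of (\ref{pair}), and we obtain
$$
\tilde s_{(1)}\tilde s=\tr\big((\Pi-p)a^2\big).
$$

To compute this trace, consider any subspace $V\subset\dd$ which is stable
under $a^2$ and complementary to a lattice. Put
$\tau(V)=\tr((\Pi_V-p)a^2)$, where $\Pi_V$ is the projection onto that lattice
along $V$. This number does not depend on the lattice, because the difference
of two such projections kills $V$ and has image in $V$. Let
$f=\tr_\g a^2=2\hv(s^0|s^0)$, a meromorphic function on $X$. The numbers
$\tau(V)$ have three properties.

(i) If $V\subset V'$ has finite codimension, then $\tau(V)-\tau(V')$ is the
trace of $a^2$ on $V'/V$. This follows by choosing nested lattices.

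(ii) $\tau(V^\perp)=-\tau(V)$. Indeed, $a^2$ is symmetric, $p^t=1-p$, and
$1-\Pi_V^t$ is a projection onto a lattice along $V^\perp$.

(iii) $\tau(uV)=\tau(V)-\sum_i\Res_{z_i}f\,du/u$ for an invertible
$u\in\CC((\zeta))^m$. Indeed, $\tau(uV)-\tau(V)=\tr((p-u^{-1}pu)a^2)$, and
this is Tate's formula for the residue.

Let $\mu\neq0$ be a meromorphic $1$-form on $X$, and put $u=\mu/d\zeta$ at
each $z_i$. By Serre duality,
$$
\Gamma_y^\perp=u\cdot H^0\big(X\setminus\{z_i\},\g_E(D+(\mu))\big).
$$
The operator $a^2$ vanishes at the points of $D$. So (i)--(iii) give
$$
2\tau(\Gamma_y)=\sum_{x\in X^\circ\setminus\{z_i\}}f(x)\on{ord}_x\mu
+\sum_i\Res_{z_i}f\,\frac{du}u .
$$
Since $\zeta$ is flat, $du/u$ is the expansion at $z_i$ of the global
meromorphic form $\nabla\mu/\mu$. At each point $x\in X^\circ$ this form has
at most a simple pole, with residue $\on{ord}_x\mu$. Along $D$ its poles are
bounded by $2D$, while $f$ vanishes on $2D$. The right hand side is therefore
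the sum of all the residues of $f\,\nabla\mu/\mu$, which is zero.\qed

\end{document}
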